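\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\kk}{\Bbbk}
\newcommand{\sd}{\mathbf s}
\newcommand{\td}{\mathbf t}
\newcommand{\bi}{\mathbf i}
\newcommand{\bh}{\mathbf h}
\newcommand{\bg}{\mathbf g}
\newcommand{\LP}{\mathcal{LP}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\bA}{\overline{\mathcal A}}
\newcommand{\bU}{\overline{\mathcal U}}
\newcommand{\tB}{\widetilde B}
\newcommand{\tG}{\widetilde G}
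\newcommand{\tX}{\widetilde X}
\newcommand{\tR}{\widetilde R}
\newcommand{\fp}{\mathfrak p}
\newcommand{\uf}{\mathrm{uf}}
\newcommand{\fr}{\mathrm f}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dv}{div}

\title[Integral cluster structures on reductive groups]{Integral cluster structures on reductive groups and closures of double Bruhat cells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected complex reductive group of any type and any isogeny class. We consider the integral form over $\Z[q^{\pm1/2}]$ of the quantized coordinate ring of $G$ and, more generally, of the closure of any double Bruhat cell in $G$. We prove that this ring is generated by the localized quantum cluster monomials that it contains, and that it is cut out of the upper quantum cluster algebra of the cell by the boundary valuations. Both statements persist over every commutative ring. We then show that the ring is a partially compactified quantum cluster algebra in the usual sense exactly when the closure is factorial. These results extend a theorem of Oya, Qin and Yakimov, which concerns simply connected simple groups and has exceptions in types $G_2$, $F_4$ and $E_8$.
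\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
The double Bruhat cells $G^{u,w}=B^+uB^+\cap B^-wB^-$ are among the founding examples of cluster theory. For a simply connected simple group $G$, Berenstein, Fomin and Zelevinsky \cite{BFZ} identified $\CC[G^{u,w}]$ with an upper cluster algebra. The quantum counterpart was conjectured in \cite{BZ} and proved by Goodearl and Yakimov \cite{GY1} and, for all reduced words, by Qin and Yakimov \cite{QY}. In these results the frozen variables are inverted. Passing from a cell to its closure requires a partial compactification, and there the equality of the cluster algebra with the upper cluster algebra is a separate problem.

Put $\A=\Z[q^{\pm1/2}]$ and $\K=\mathbb Q(q^{1/2})$. Let $G$ be simply connected and simple, and let $\sd$ be a Berenstein--Zelevinsky seed of its open cell $G^{w_0,w_0}$. Building on \cite{Oya,QY}, Oya, Qin and Yakimov \cite[Theorem A]{OQY} proved that $R_q[G]_\A$ is the partially compactified upper quantum cluster algebra $\bU(\sd)$. They also obtained equality with the cluster algebra $\bA(\sd)$: over $\A$ outside types $G_2$, $F_4$, $E_8$, after inverting $q^2+1$ in type $G_2$, and over $\K$ in type $E_8$. Type $F_4$ was then settled over $\K$ by Dey \cite{Dey} and over $\CC$ by Desmet and Dey \cite{DD}. In another direction, Song and Ye \cite{SY} constructed classical upper cluster structures on reductive groups with simply connected derived subgroup.

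We extend the theorem of \cite{OQY} to every connected reductive group and to the closure of every double Bruhat cell, with no scalar inverted. The proofs in \cite{Oya,OQY,Dey,DD} show that generalized minors generate the coordinate ring. This is already false for $PGL_2$: in the coordinates $a,b,c,d$ of $SL_2$, the minors generate $\CC[a^2,b^2,c^2,d^2]$, which does not contain $ab$. We therefore use a larger supply of cluster monomials, and make no claim about generation by minors.

\subsection{Integral results}
Let $G$ be a connected complex reductive group with Weyl group $W$, and let $\bi$ be a reduced word of $(u,w)\in W\times W$. It determines a Berenstein--Zelevinsky seed $\sd_\bi$ for a finite cover $\tG$ of $G$. Let $\cU(\sd_\bi)^\circ$ be the part of its upper quantum cluster algebra on which the kernel of $\tG\to G$ acts trivially. Each irreducible component $D$ of $\overline{G^{u,w}}\setminus G^{u,w}$ defines a monomial valuation $\nu_D$ on the quantum torus, through the orders of vanishing of the initial cluster along $D$. Put
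\[
\bU_G(\bi)=\{z\in\cU(\sd_\bi)^\circ\mid \nu_D(z)\ge0\text{ for all }D\},
\]
and let $\bA_G(\bi)$ be the subalgebra generated by the localized cluster monomials that lie in $\bU_G(\bi)$. This is modelled on the definition of an ordinary cluster algebra by global monomials in \cite{GHKK}. For $G$ simply connected and simple and $u=w=w_0$, these are the algebras $\bU(\sd)$ and $\bA(\sd)$ above (Remark \ref{rem:usual}).

\begin{thmintro}[= Theorem \ref{thm:main}]\label{A}
For every connected complex reductive group $G$, every $(u,w)\in W\times W$ and every reduced word $\bi$ of $(u,w)$,
\[
R_q[\overline{G^{u,w}}]_\A=\bA_G(\bi)=\bU_G(\bi).
\]
In particular, $R_q[G]_\A$ is generated over $\A$ by the quantum cluster monomials that it contains.
\end{thmintro}

The proof is uniform in the type and has three steps. First, we cut a seed of the base affine space in two at a Weyl group element $v$. Both halves are seeds of quantum unipotent subgroups, and this gives generation on the $v$-translate of the big cell. For $v=e$ this is the localization used in \cite{GLS} and \cite[Section 4]{OQY}, and the cut resembles the splicing of \cite{GKSS}. Second, we glue these local statements using standard monomials, in the spirit of Lakshmibai, Seshadri and Littelmann \cite{Li}. Third, we identify restriction to a smaller cell with an instance of Qin's freezing operators \cite{Q2}.

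\subsection{Results over arbitrary commutative unital rings}
The algebras above can be defined over any ground ring, using the framework of \cite[Section 3]{OQY}.

\begin{thmintro}[= Theorem \ref{thm:rings}]\label{B}
In the setting of Theorem \ref{A}, let $\kk$ be a commutative unital ring with a chosen unit $q^{1/2}$. Then
\[
R_q[\overline{G^{u,w}}]_\kk=\bA_G(\bi)_\kk=\bU_G(\bi)_\kk .
\]
\end{thmintro}

This covers all roots of unity in all characteristics. For $q^{1/2}=1$ it covers the coordinate rings of all split reductive group schemes.

\subsection{A criterion for the usual form of partial compactification}
One usually partially compactifies by declining to invert some frozen variables. Write $\bA(\td,S)\subseteq\bU(\td,S)$ for the algebras of a quantum seed $\td$ in which only the frozen variables indexed by $S$ are inverted. We determine when our rings have this form. Let $X\subseteq\tX$ be the character lattices of $G$ and $\tG$, and put
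\[
\Phi(v)=\{\beta\text{ a positive root}\mid \ell(vs_\beta)=\ell(v)-1\}.
\]

\begin{thmintro}[proved in Section \ref{sec:criterion}]\label{C}
The following conditions are equivalent.
\begin{enumerate}
\item There are a quantum seed $\td$ and a set $S$ of frozen vertices such that $R_q[\overline{G^{u,w}}]_\kk\simeq\bA(\td,S)_\kk=\bU(\td,S)_\kk$ for all $\kk$.
\item $R_q[\overline{G^{u,w}}]_\K\simeq\bU(\td,S)_\K$ as $\K$-algebras, for some $\td$ and $S$.
\item The ring $\CC[\overline{G^{u,w}}]$ is factorial.
\item The following map is surjective:
\begin{align*}
\{(\lambda,\mu)\in\tX^2\mid\lambda+\mu\in X\}&\longrightarrow\Z^{\Phi(u)}\oplus\Z^{\Phi(w^{-1})},\\
(\lambda,\mu)&\longmapsto\bigl((\langle\lambda,\beta^\vee\rangle)_\beta,(\langle\mu,\beta^\vee\rangle)_\beta\bigr).
\end{align*}
\end{enumerate}
\end{thmintro}

Thus (1) holds for $G$ itself exactly when $[G,G]$ is simply connected. It holds for a standard parabolic subgroup exactly when the Levi factor has simply connected derived subgroup. It fails for $G=SL_4$ and $u=s_2s_1s_3s_2$, where $|\Phi(u)|=4$. The more general boundary valuations in Theorem \ref{A} are therefore unavoidable.

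\subsection{Convention}
Algebras are over $\A$ unless a subscript names another ring. We write $z|_1$ for the specialization of $z$ at $q^{1/2}=1$. For $I'\subseteq I$ we regard $\Z^{I'}$ as a sublattice of $\Z^I$.

\section{Background on quantized coordinate rings}

\subsection{Reductive groups}
Fix opposite Borel subgroups $B^\pm$ of $G$, and let $X$ be the character lattice of $H=B^+\cap B^-$. Let $(c_{ij})_{i,j=1}^r$ be the Cartan matrix and put $N=\ell(w_0)$. Let $\tG=G^{\mathrm{sc}}\times Z$, where $G^{\mathrm{sc}}$ is the simply connected cover of $[G,G]$ and $Z$ is the connected centre of $G$. Its character lattice is $\tX=P\oplus X^*(Z)$, where $P=\bigoplus_i\Z\varpi_i$. The sublattice $X$ has finite index and contains the roots, so $W$ acts trivially on $\tX/X$. Let $\varrho\in X$ be the sum of the positive roots. It is strictly dominant and $-w_0\varrho=\varrho$.

Let $R=R_q[G]_\A$ and $\tR=R_q[\tG]_\A$ be Lusztig's integral forms \cite{Lu1,Lu2}. They are spanned by the duals of the canonical bases of the modified quantized enveloping algebras, and they specialize to $\CC[G]$ and $\CC[\tG]$. Write $c(\xi,\eta)$ for matrix coefficients, $\eta_{v\mu}$ for the extremal vectors of the module $V(\mu)_\A$ of highest weight $\mu$, and $\Delta_{v\mu,v'\mu}\in\tR$ for the generalized quantum minors. The minors are multiplicative in $\mu$. Whenever they are invertible, we extend the notation multiplicatively to all $\mu\in\tX$.

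The algebra $\tR$ is graded by $\tX\times\tX$, with $\Delta_{\gamma,\delta}$ of weight $(\gamma,\delta)$. We call $\delta$ the right weight, and its class in $\tX/X$ the \emph{central degree}. A superscript $\circ$ denotes the component of central degree zero. By construction $R=\tR^\circ$.

The algebra $\tR$ is the tensor product of $\A[X^*(Z)]$ and the algebras of the simple factors of $G^{\mathrm{sc}}$. Results quoted for simple groups will be applied to $\tG$ factor by factor. For upper cluster algebras this is justified by Lemma \ref{lem:product}.

\subsection{Standard monomials}
For $y\in\{e,w_0\}$ and dominant $\mu\in\tX$, put
\[
R^y_\mu=\{c(\xi,\eta_{y\mu})\mid\xi\in\operatorname{Hom}_\A(V(\mu)_\A,\A)\}\subset\tR .
\]

\begin{lemma}\label{lem:smt}
Let $y\in\{e,w_0\}$.
\begin{enumerate}
\item[(a)] $R^y_\mu R^y_{\mu'}=R^y_{\mu+\mu'}$, and $c(\xi,\eta_\mu)\mapsto c(\xi,\eta_{w_0\mu})$ is an algebra isomorphism $\bigoplus_\mu R^e_\mu\to\bigoplus_\mu R^{w_0}_\mu$.
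\item[(b)] An element of $\tR$ of right weight $\zeta$ lies in $R^{w_0}_{n\varrho}R^e_{\zeta+n\varrho}$ for all large $n$.
\item[(c)] There is a finite set $E\subset R^y_\varrho$ with the following property. For every $n$, the module $R^y_{n\varrho}$ is spanned by products of at most $2N+1$ factors, each of which lies in $E$ or is a power of some $\Delta_{v\varrho,y\varrho}$, $v\in W$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Sections 27.1 and 27.3]{Lu1}, the module $V(\mu_1)_\A\otimes\dots\otimes V(\mu_n)_\A$ has a canonical basis $b_1\diamond\dots\diamond b_n$, which is unitriangular with respect to the tensors $b_1\otimes\dots\otimes b_n$ of canonical basis elements. The submodule $V(\sum\mu_i)_\A$ is spanned by a subset of this basis. The subset is indexed by the tuples in the highest connected component of the tensor product crystal. Call these tuples standard.

(a) Under this embedding $\eta_{y(\mu+\mu')}=\eta_{y\mu}\otimes\eta_{y\mu'}$. So, for both values of $y$, multiplication is the transpose of the split injection $V(\mu+\mu')_\A\to V(\mu)_\A\otimes V(\mu')_\A$.

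(b) Put $\eta=\eta_{-n\varrho}\otimes\eta_{\zeta+n\varrho}$. By \cite[Theorems 24.3.3 and 25.2.1]{Lu1}, the canonical basis elements $\dot b\in\dot U1_\zeta$ with $\dot b\eta\ne0$ map bijectively onto an $\A$-basis of $V(n\varrho)_\A\otimes V(\zeta+n\varrho)_\A$. Moreover, any given $\dot b$ satisfies $\dot b\eta\neq0$ for large $n$. Its dual basis element is then $c(\xi,\eta)$ for an integral functional $\xi$, and this lies in $R^{w_0}_{n\varrho}R^e_{\zeta+n\varrho}$.

(c) Let $E$ consist of the elements $c_b=c(b^*,\eta_{y\varrho})$, where $b$ runs over the canonical basis of $V(\varrho)$. Pair the products $c_{b_1}\cdots c_{b_n}$ indexed by standard tuples with the canonical basis of $V(n\varrho)$. The resulting matrix is a principal submatrix of a unitriangular matrix. Hence these products form a basis of $R^y_{n\varrho}$.

Now use the path model of crystals \cite{Li,Ka,Jo}. Each $b_i$ is a Lakshmibai--Seshadri path of shape $\varrho$. For a standard tuple, the concatenation of these paths is a Lakshmibai--Seshadri path of shape $n\varrho$, up to parametrization. Its successive directions form a strict chain in the Bruhat order, so it changes direction at most $N$ times. If the path $b_i$ is straight, then it has an extremal weight $v\varrho$, and $c_{b_i}=\Delta_{v\varrho,y\varrho}$. Grouping equal consecutive straight paths proves the claim.
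\end{proof}

\subsection{Closures of double Bruhat cells}\label{sec:closures}
The map $G\to G/B^+\times G/B^-$ is an $H$-torsor over an open subset. The cell $G^{u,w}$ is the preimage of a product of Schubert cells, so its divisor class group is trivial. Its closure is the preimage of a product of Schubert varieties, so it is a normal affine variety. The boundary is the union of the prime divisors $\overline{G^{us_\beta,w}}$ for $\beta\in\Phi(u)$ and $\overline{G^{u,s_\beta w}}$ for $\beta\in\Phi(w^{-1})$. Denote the set of these divisors by $\cD$.

The cover $\tG\to G$ is \'etale and matches the strata, so we use the same notation $\cD$ and $\ord_D$ for both groups. On $\overline{\tG^{u,w}}$, the Chevalley formula gives
\begin{equation}\label{eq:chevalley}
\begin{split}
\dv\Delta_{u\lambda,\lambda}|_1&=\sum_{\beta\in\Phi(u)}\langle\lambda,\beta^\vee\rangle\,\overline{\tG^{us_\beta,w}},\\
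\dv\Delta_{\mu,w^{-1}\mu}|_1&=\sum_{\beta\in\Phi(w^{-1})}\langle\mu,\beta^\vee\rangle\,\overline{\tG^{u,s_\beta w}}.
\end{split}
\end{equation}

Let $J_{u,w}\subset\tR_\K$ be the quantized ideal of the closure, as in \cite[Section 9]{BZ}. We use the following standard properties; see \cite[Chapters 9 and 10]{Jo} and \cite{HLT}.
\begin{enumerate}
\item[(J1)] The ideals $J_{u,w}$ are completely prime, and they are exactly the graded prime ideals of $\tR_\K$. If $u'\le u$ and $w'\le w$, then $J_{u,w}\subseteq J_{u',w'}$.
\item[(J2)] A minor $\Delta_{v\lambda,\lambda}$ or $\Delta_{\lambda,v\lambda}$ lies in $J_{u,w}$ if and only if its classical limit vanishes on $\tG^{u,w}$. These conditions determine $(u,w)$.
\end{enumerate}
We define
\[
\tR^{u,w}=\tR/(\tR\cap J_{u,w}),\qquad R_q[\overline{G^{u,w}}]_\A=R^{u,w}=(\tR^{u,w})^\circ ,
\]
and $R_q[\overline{G^{u,w}}]_\kk=R^{u,w}\otimes_\A\kk$. Note that $R^{w_0,w_0}=R$.

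\section{Quantum cluster algebras and their partial compactifications}

\subsection{Seeds and tropical properties}
A quantum seed $\sd=(\tB,\Lambda,(x_i)_{i\in I})$ has vertex set $I=I_\uf\sqcup I_\fr$ and quantum torus $\LP(\sd)$, in which $x^mx^{m'}=q^{\Lambda(m,m')/2}x^{m+m'}$. Compatibility means that
\[
\Lambda(m,\tB e_k)=d_km_k\qquad(m\in\Z^I,\ k\in I_\uf)
\]
for nonzero integers $d_k$ of a common sign. We allow either sign. Negating $\tB$ does not change the exchange relations, and negating $\Lambda$ replaces every algebra by its opposite.

The upper cluster algebra $\cU(\sd)$ is the intersection of the quantum tori of all seeds obtained from $\sd$ by mutations. For $S\subseteq I_\fr$, the subalgebra $\bU(\sd,S)$ consists of the elements that are polynomial in the $x_j$, $j\in I_\fr\setminus S$, in every seed. The algebra $\bA(\sd,S)$ is generated by all cluster variables, frozen ones included, and the $x_j^{-1}$ with $j\in S$. We omit $S$ when it is empty. A \emph{frozen factor} is a Laurent monomial in the frozen variables. A \emph{localized cluster monomial} is a normalized product of a cluster monomial and a frozen factor. The versions of these notions over $\kk$ are those of \cite[Section 3.2]{OQY}.

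An element is \emph{$m$-pointed} if it has the form $x^m+\sum_{0\ne n\ge0}c_nx^{m+\tB n}$; we then call $m$ its degree. An element of $\cU(\sd)$ is \emph{$[m]$-pointed} if it is $\varphi_{\sd',\sd}(m)$-pointed in every seed $\sd'$. Here $\varphi_{\sd',\sd}$ is the composite of the tropical mutations
\[
m_k\mapsto-m_k,\qquad m_i\mapsto m_i+[b_{ik}]_+[m_k]_+-[-b_{ik}]_+[-m_k]_+\quad(i\ne k),
\]
where $[a]_+=\max(a,0)$. Localized cluster monomials have this property, and they specialize to the classical ones. We need three known results.

\begin{enumerate}
\item[(F1)] Over any $\kk$, the order of an element of $\cU(\sd)_\kk$ in a frozen variable is the same in all seeds \cite[Lemma 3.11]{OQY}.
\item[(F2)] Let $\sd$ be injective-reachable. Any family of $[m]$-pointed elements, one for each $m\in\Z^I$, is a basis of $\cU(\sd)$ and specializes to a basis of $\cU(\sd)_\kk$. If $m$ is the degree of a localized cluster monomial, then that monomial is the only $[m]$-pointed element. See \cite[Theorem 4.3.1, Lemma 3.4.12]{Q1} and \cite[Section 3.3]{OQY}.
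\item[(F3)] Let $m$ be the degree of a cluster monomial and let $I'\subseteq I_\uf$. Then there is a seed, reached by mutations in $I'$, and a monomial in its variables indexed by $I'$, whose degree agrees with $m$ on $I'$. This is the enough $g$-pairs property of Cao and Li \cite{CL}.
\end{enumerate}

\subsection{Valuations, coefficients and products}

\begin{lemma}\label{lem:val}
\begin{enumerate}
\item[(a)] Let $\nu$ be a valuation on $\LP(\sd)$ that vanishes on $\A\setminus\{0\}$. For every exchange relation $xx'=M_1+M_2$, we have $\nu(x)+\nu(x')=\min(\nu(M_1),\nu(M_2))$.
\item[(b)] For every translation-invariant total order on $\Z^I$, the leading coefficient of a localized cluster monomial is a power of $q^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By compatibility, $xM_a=q^{c_a}M_ax$ with $c_1\ne c_2$. Hence
\begin{equation}\label{eq:comm}
x(M_1+M_2)-q^{c_2}(M_1+M_2)x=(q^{c_1}-q^{c_2})M_1x .
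\end{equation}
This gives $\nu(M_1)\ge\nu(M_1+M_2)$, and likewise for $M_2$, which proves (a). Since $c_1\ne c_2$, the leading exponents of $M_1$ and $M_2$ differ. So (b) follows by induction on the number of mutations.
\end{proof}

The next lemma is a variant of Qin's change of coefficients \cite[Section 4]{Q2}, in which some frozen variables remain non-inverted.

\begin{lemma}\label{lem:coeff}
Let $S\subseteq I_\fr$. Let $\sd'=(\tB',\Lambda',(x_i)_{i\in I\setminus S})$ be a quantum seed with the same integers $d_k$ as $\sd$, where $\tB'$ is obtained from $\tB$ by deleting the rows in $S$. If $\bA(\sd')=\bU(\sd')$, then $\bA(\sd,S)=\bU(\sd,S)$.
\end{lemma}

\begin{proof}
Grade the two quantum tori by the cokernels of $\tB$ and $\tB'$. Cluster variables are homogeneous, so the upper cluster algebras are graded. Let $\pr\colon\Z^I\to\Z^{I\setminus S}$ be the projection, and define an $\A$-linear map by $\theta(x^m)=x^{\pr m}$. Since $\tB'$ has full rank, $\theta$ is injective on each homogeneous component. The form $\Lambda-\pr^*\Lambda'$ vanishes if one argument is a column of $\tB$. Therefore $\theta$ is multiplicative on homogeneous elements, up to a power of $q^{1/2}$.

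The map $\theta$ sends each cluster variable with index outside $S$ to the corresponding cluster variable of $\sd'$. Indeed, the coefficients $c_n$ of their pointed expansions agree \cite[Remark 3.3]{OQY}. Their degrees correspond because, at $q^{1/2}=1$, the map $\theta$ sets $x_j=1$ for $j\in S$.

Let $z\in\bU(\sd,S)$ be homogeneous. Clear denominators in its expansion in any seed and apply $\theta$. This shows that $\theta(z)\in\bU(\sd')$. So $\theta(z)$ is a linear combination of products of cluster variables, all in the same homogeneous component. Lift each product to a product of cluster variables of $\sd$. After multiplication by a Laurent monomial in the $x_j$, $j\in S$, the lift lies in the component of $z$. By injectivity, $z$ is a linear combination of the resulting elements of $\bA(\sd,S)$.
\end{proof}

\begin{lemma}\label{lem:product}
Let $\sd_1\sqcup\sd_2$ be the direct sum of two quantum seeds. If $\bU(\sd_2)$ is free over $\A$, then $\bU(\sd_1\sqcup\sd_2)=\bU(\sd_1)\otimes\bU(\sd_2)$.
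\end{lemma}

\begin{proof}
Let $z$ lie in the left side. Mutating one seed at a time shows that $z$ lies in both $\LP(\sd_1)\otimes\bU(\sd_2)$ and $\bU(\sd_1)\otimes\LP(\sd_2)$. Write $z=\sum z_i\otimes e_i$, where the $e_i$ form a basis of $\bU(\sd_2)$. Then $z_i\in\LP(\sd_1)\cap\bU(\sd_1)_\K$, which equals $\bU(\sd_1)$ by \cite[Lemma 4.3]{OQY}. The other inclusion is clear.
\end{proof}

\subsection{Berenstein--Zelevinsky quantum seeds}\label{sec:BZ}
Let $\bi=(i_1,\dots,i_\ell)$ be a reduced word of $(u,w)$, with negative letters for $u$ and positive letters for $w$. Let $\varepsilon_k$ be the sign of $i_k$, and let $(u_{\le k},w_{\le k})$ be the product of the first $k$ letters. For $-r\le k\le-1$, put $i_k=-k$ and $u_{\le k}=w_{\le k}=e$. Let $k^+$ be the least $j>k$ with $|i_j|=|i_k|$, or $\infty$ if there is none.

The seed $\sd_\bi$ has the variables
\[
x_k=\Delta_{u_{\le k}\varpi_{|i_k|},\,w^{-1}w_{\le k}\varpi_{|i_k|}},\qquad k\in[-r,-1]\cup[1,\ell].
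\]
The vertex $k$ is unfrozen if $k\ge1$ and $k^+\le\ell$. The form $\Lambda$ records the $q$-commutation of these minors, and
\begin{equation}\label{eq:B}
b_{jk}=\begin{cases}
\varepsilon_k&\text{if }k=j^+,\\
-\varepsilon_j&\text{if }j=k^+,\\
\varepsilon_kc_{|i_j|,|i_k|}&\text{if }j<k<j^+<k^+\text{ and }\varepsilon_k=\varepsilon_{j^+},\\
&\text{or }j<k<k^+<j^+\text{ and }\varepsilon_k=-\varepsilon_{k^+},\\
-\varepsilon_jc_{|i_j|,|i_k|}&\text{if }k<j<k^+<j^+\text{ and }\varepsilon_j=\varepsilon_{k^+},\\
&\text{or }k<j<j^+<k^+\text{ and }\varepsilon_j=-\varepsilon_{j^+},\\
0&\text{otherwise.}
\end{cases}
\end{equation}
This is the sign of \cite{BFZ}, which is opposite to that of \cite{BZ,OQY}. We adjoin a set $S_Z$ of frozen vertices with zero rows, whose variables are the central units given by a basis of $X^*(Z)$. The resulting vertex set is denoted by $I_\bi$. All exchange relations are homogeneous for the weight grading. Up to powers of $q^{1/2}$, the frozen factors are the elements $\Delta_{u\lambda,\lambda}\Delta_{\mu,w^{-1}\mu}$ with $\lambda,\mu\in\tX$.

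The matrix \eqref{eq:B} is local in the following sense. Let $\bh=(\mathbf a,\bi,\mathbf b)$ be a concatenation. Embed $I_\bi$ in $I_\bh$ by sending the vertex $-i$ to the last vertex with letter $\pm i$ that precedes the subword $\bi$. Then the column of each unfrozen vertex of $\sd_\bi$ is the same in both seeds; in particular it is supported on $I_\bi$. If the letters of $\mathbf a$ are positive and those of $\mathbf b$ are negative, the variables indexed by $I_\bi$ agree as well.

We use the following results on these seeds.

\begin{enumerate}
\item[(S1)] The ordered monomials in the variables of $\sd_\bi$ are linearly independent modulo $J_{u,w}$, and all seeds of $(u,w)$ are mutation equivalent \cite[Theorem A]{QY}. We have $\cU(\sd_\bi)_\CC=\CC[\tG^{u,w}]$ \cite[Theorem 2.10]{BFZ}, and $\sd_\bi$ is injective-reachable \cite{SW}.
\item[(S2)] If $\bh$ is a reduced word of $(w_0,w_0)$, then $\tR=\bU(\sd_\bh,S_Z)$ \cite[Theorem 4.1]{OQY}.
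\item[(S3)] For such $\bh$, the algebra $\cU(\sd_\bh)$ has a basis of $[m]$-pointed elements $L_m$, $m\in\Z^{I_\bh}$, namely the common triangular basis \cite{Q2}. This holds for either sign of $\tB$; see \cite[Section 2.1]{QY}. The $L_m$ with $m\in C$ form a basis of $\tR$, where $C$ is defined by inequalities $(\varphi_{\sd_j,\sd_\bh}(m))_j\ge0$ for $j\in I_\fr\setminus S_Z$ and suitable seeds $\sd_j$ \cite[Sections 3.3 and 3.4]{OQY}. Note that the functions in these inequalities are continuous and positively homogeneous.
\item[(S4)] Take a reduced word whose letters all have the same sign, and keep only the rows $1,\dots,\ell$ of \eqref{eq:B}. This is the exchange matrix of a quantum seed $\td$ with $|d_k|=(\alpha_{|i_k|},\alpha_{|i_k|})$, the same values as for $\sd_\bi$, such that $\bA(\td)=\bU(\td)$. This algebra is the integral form of a quantum unipotent subgroup, and is free over $\A$ \cite[Theorem 7.3]{GY2}.
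\end{enumerate}

\subsection{Partial compactification along the boundary}

\begin{definition}\label{def:main}
For $D\in\cD$ and $z=\sum c_mx^m\in\LP(\sd_\bi)_\kk$, put
\[
\nu_D(z)=\min\Bigl\{\sum_km_k\ord_D(x_k|_1)\Bigm|c_m\ne0\Bigr\}.
\]
Let $\bU_G(\bi)_\kk$ be the set of $z\in\cU(\sd_\bi)^\circ_\kk$ with $\nu_D(z)\ge0$ for all $D\in\cD$. Let $\bA_G(\bi)_\kk$ be the $\kk$-subalgebra generated by the localized cluster monomials in $\bU_G(\bi)_\kk$.
\end{definition}

\begin{remark}\label{rem:usual}
Let $u=w=w_0$. By \eqref{eq:chevalley}, the divisors of the frozen variables $x_j|_1$ with $j\notin S_Z$ are exactly the elements of $\cD$. No other initial variable $x_k|_1$ vanishes on $D=\dv x_j|_1$, because (S2) shows that $(x_kx_j^{-1})|_1\notin\CC[\tG]$. So $\nu_D$ is the order in $x_j$. If $G$ is semisimple and simply connected, (F1) now gives $\bU_G(\bi)_\kk=\bU(\sd_\bi)_\kk$ and $\bA_G(\bi)_\kk=\bA(\sd_\bi)_\kk$.
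\end{remark}

\section{Cluster algebra structure on the integral form of $R_q[G]$}

In this section, cluster monomials refer to the seeds of $(w_0,w_0)$. Let $M$ be the $\A$-algebra generated by those of central degree zero. By (S1) it does not depend on the reduced word, and by (S2) it is contained in $R$.

\begin{theorem}\label{thm:gen}
We have $R_q[G]_\A=M$.
\end{theorem}

We begin with a local statement.

\begin{proposition}\label{prop:local}
Let $y\in\{e,w_0\}$ and $v\in W$, and put $\Delta=\Delta_{v\varrho,y\varrho}$. Let $\mu\in X$ be dominant and $f\in R^y_\mu$. Then $f\Delta^a$ and $\Delta^af$ lie in $M$ for all large $a$.
\end{proposition}

\begin{proof}
Choose a reduced word $\mathbf j=(j_1,\dots,j_N)$ of $w_0$ whose first $p=\ell(v)$ letters form a word of $v$. Put $\bh=(\mathbf j,-\mathbf j)$ if $y=e$, and $\bh=(-\mathbf j,\mathbf j)$ if $y=w_0$. Let $\td$ be the subseed of $\sd_\bh$ determined by the subword $-\mathbf j$, with vertices labelled by $I_{-\mathbf j}$. Apart from the central units, it has $N+r$ variables, namely the distinct minors
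\[
\Delta_{s_{j_1}\cdots s_{j_k}\varpi_i,\,y\varpi_i},\qquad 0\le k\le N,\quad 1\le i\le r.
\]

\emph{Step 1: $f\in\bU(\td,S_Z)$.} In this step we may multiply $f$ by a central unit and assume $\mu\in P$. By Weyl's dimension formula, the sum of the $R^y_\lambda\otimes\K$ over dominant $\lambda\in P$ has Gelfand--Kirillov dimension at most $N+r$. Suppose that the Laurent expansion of $f$ in $\sd_\bh$ involved a variable outside $\td$. Comparing top or bottom degrees in that variable, we would find that the ordered monomials in $f$ and the $N+r$ minors above are linearly independent. This is impossible, so $f\in\LP(\td)$.

Mutations of $\td$ involve only variables of $\td$. Since $f\in\cU(\sd_\bh)$, it follows that $f\in\cU(\td)$. The isomorphism of Lemma \ref{lem:smt}(a) matches the Laurent expansions for $y=e$ with those for $y=w_0$. The variables $\Delta_{w_0\varpi_i,y\varpi_i}$ are frozen in $\sd_\bh$ when $y=e$, and the variables $\Delta_{\varpi_i,y\varpi_i}$ are frozen in $\sd_\bh$ when $y=w_0$. By (S2), the expansion of $f$ is therefore polynomial in both families. Now apply (F1).

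\emph{Step 2: cutting the seed at $v$.} Partition the vertices of $\td$ into
\[
I_1=\{k\mid k^+\le p\},\qquad S=\{k\mid k\le p<k^+\}\cup S_Z,\qquad I_2=\{k\mid k>p\}.
\]
The Laurent monomials in the variables indexed by $S$ are the $\Delta_{v\lambda,y\lambda}$ with $\lambda\in\tX$. Let $\td_v$ be obtained from $\td$ by freezing all vertices of $S$. By Step 1, $f\in\bU(\td_v,S)$.

By \eqref{eq:B}, all entries between $I_1$ and $I_2$ vanish. The submatrix on $I_2$ is the matrix of (S4) for $(-j_{p+1},\dots,-j_N)$. Relabel $I_1$ by $k\mapsto p+1-k^+$. This reflects the intervals $[k,k^+]$, so the submatrix on $I_1$ becomes the negative of the matrix of (S4) for $(-j_p,\dots,-j_1)$.

Let $\td_1,\td_2$ be the corresponding seeds of (S4). Adjust the signs of their two matrices so that their exchange matrices and integers $d_k$ agree with those of $\td_v$. Lemma \ref{lem:product} gives $\bA(\td_1\sqcup\td_2)=\bU(\td_1\sqcup\td_2)$. Lemma \ref{lem:coeff} then gives $f\in\bA(\td_v,S)$.

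\emph{Step 3: adjusting central degrees.} By Step 2, $f$ is an $\A$-linear combination of products $\Delta_{v\lambda,y\lambda}z_1\cdots z_n$ with $\lambda\in\tX$. Here each $z_i$ belongs to a cluster of $\tR$ that contains all variables indexed by $S$. In particular, $z_i$ $q$-commutes with them. We may assume that each product has central degree zero.

Every class in $\tX/X$ contains a dominant weight. Choose dominant $\lambda_i$ such that $z_i'=z_i\Delta_{v\lambda_i,y\lambda_i}$ has central degree zero. Then $z_i'$ is a cluster monomial up to a power of $q^{1/2}$, so $z_i'\in M$. Up to such a power, the product equals $\Delta_{v\lambda',y\lambda'}z_1'\cdots z_n'$ with $\lambda'\in X$. Multiplying by $\Delta^a$ on either side replaces $\lambda'$ by $\lambda'+a\varrho$. For large $a$ this weight is dominant, and the product lies in $M$.
\end{proof}

\begin{proposition}\label{prop:large}
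Let $y\in\{e,w_0\}$ and let $\mu\in X$ be dominant. Then $R^y_{\mu+n\varrho}\subset M$ for all large $n$.
\end{proposition}

\begin{proof}
Suppose not. By Lemma \ref{lem:smt}(a), for infinitely many $n$ there is a product $g_nh_n\notin M$, where $g_n$ belongs to a fixed finite basis of $R^y_\mu$ and $h_n\in R^y_{n\varrho}$ is one of the products in Lemma \ref{lem:smt}(c). Apart from the exponents of the minors, there are finitely many possibilities for $g_nh_n$.

Pass to a subsequence on which only these exponents vary, and each is either constant or tends to infinity. At least one tends to infinity. Merging the constant factors, we obtain
\[
g_nh_n=f_0\,\Delta_1^{a_1}f_1\,\Delta_2^{a_2}\cdots f_{t-1}\,\Delta_t^{a_t}f_t,\qquad t\ge1.
\]
Here the minors $\Delta_i=\Delta_{v_i\varrho,y\varrho}$ and the elements $f_i\in R^y_{\mu_i}$, $\mu_i\in X$, are fixed, and all $a_i\to\infty$. Write $a_t=a'+a''$ with $a',a''\to\infty$. In the factorization
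\[
g_nh_n=(f_0\Delta_1^{a_1})\cdots(f_{t-2}\Delta_{t-1}^{a_{t-1}})(f_{t-1}\Delta_t^{a'})(\Delta_t^{a''}f_t),
\]
every bracket eventually lies in $M$ by Proposition \ref{prop:local}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Let $f\in R$ have right weight $\zeta\in X$. By Lemma \ref{lem:smt}(b), $f\in R^{w_0}_{n\varrho}R^e_{\zeta+n\varrho}$ for all large $n$. By Proposition \ref{prop:large}, both factors are contained in $M$ for all large $n$.
\end{proof}

\section{Cluster algebra structures on closures of double Bruhat cells}

Fix a reduced word $\bi$ of $(u,w)$. Extend it to a reduced word $\bh=(\mathbf a,\bi,\mathbf b)$ of $(w_0,w_0)$, with positive letters in $\mathbf a$ and negative letters in $\mathbf b$. With $C$ as in (S3), put $C_\bi=C\cap\Z^{I_\bi}$.

\begin{theorem}\label{thm:main}
Laurent expansion in $\sd_\bi$ identifies $R^{u,w}$ with $\bA_G(\bi)=\bU_G(\bi)$.
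\end{theorem}

\subsection{Restriction to a closure}

\begin{proposition}\label{prop:restrict}
There is a graded algebra homomorphism $\pi_\bi\colon\tR\to\cU(\sd_\bi)$ with kernel $\tR\cap J_{u,w}$ that sends the minors of $\sd_\bi$ to the corresponding variables. It has the following properties.
\begin{enumerate}
\item[(a)] $\cU(\sd_\bi)$ has a basis of $[m]$-pointed elements $L'_m$, $m\in\Z^{I_\bi}$, such that those with $m\in C_\bi$ form a basis of $\tR^{u,w}=\pi_\bi(\tR)$.
\item[(b)] Every cluster monomial of $\tR$ is sent to zero or to a localized cluster monomial.
\item[(c)] At $q^{1/2}=1$, the map $\pi_\bi$ is restriction of functions, and $\tR^{u,w}\otimes_\A\CC=\CC[\overline{\tG^{u,w}}]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Pass from $\bh$ to $\bi$ by repeatedly deleting a positive first letter or a negative last letter. Consider one step $\bg\to\bg'$, and let $J\subseteq J'$ be the corresponding ideals. Then $I_\bg=I_{\bg'}\sqcup\{j\}$ for a frozen vertex $j$. The minor $x_j$ lies in $J'$, by (J2) and \eqref{eq:chevalley}.

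Let $k$ be the vertex with $k=j^+$ or $j=k^+$. If $k$ is unfrozen in $\sd_\bg$, it is the only vertex that becomes frozen in $\sd_{\bg'}$, and by \eqref{eq:B} the only nonzero entry of row $j$ is $b_{jk}=1$. Otherwise row $j$ is zero. Let $\tau$ be the homomorphism that sets $x_j=0$, defined on those elements of $\LP(\sd_\bg)$ that are polynomial in $x_j$.

\emph{Construction of $\pi_\bi$.} The map $\pi_\bh$ is given by (S2). Suppose that $\pi_\bg\colon\tR\to\LP(\sd_\bg)$ has been constructed, and let $f\in\tR$. Write $x_j^ax^d\pi_\bg(f)=F$, where $F$ is a polynomial in the variables, $x^d$ is a monomial not involving $x_j$, and $a\ge0$ is minimal. Read with minors, this identity holds modulo $J$, hence modulo $J'$.

If $a>0$, then the nonzero polynomial $\tau(F)$ vanishes modulo $J'$, contradicting (S1). So $a=0$, and we may put $\pi_{\bg'}=\tau\pi_\bg$. The congruence $x^df\equiv\tau(F)$ modulo $J'$ shows that the kernel of $\pi_{\bg'}$ is $\tR\cap J'$. The same congruence for classical functions shows that $\pi_{\bg'}$ specializes to restriction.

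\emph{Pointed elements.} Let $z\in\cU(\sd_\bg)$ be $[m]$-pointed with $m_j\ge0$. Row $j$ is nonnegative, so $\tau(z)$ is defined, and it is zero if $m_j>0$. We claim that if $m_j=0$, then $\tau(z)$ is an $[m]$-pointed element of $\cU(\sd_{\bg'})$.

Indeed, mutations at unfrozen vertices of $\sd_{\bg'}$ do not involve $x_j$. They preserve row $j$, the coordinate $m_j$, and the decomposition of $z$ by powers of $x_j$. In each seed reached in this way, $\tau(z)$ is therefore obtained from the pointed expansion of $z$ by discarding the terms with $n_k>0$. This proves the claim. Thus $\tau$ acts on $z$ as the freezing operator of \cite{Q2}.

(a) For $m\in\Z^{I_\bi}$, apply the successive maps $\tau$ to $L_m$. We obtain $[m]$-pointed elements $L'_m$, which form a basis of $\cU(\sd_\bi)$ by (F2). For $m\in C$, the image of $L_m$ is polynomial in the deleted variable at every step. Hence $\pi_\bi(L_m)=L'_m$ if $m\in C_\bi$, and $\pi_\bi(L_m)=0$ otherwise.

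(b) In the same way, the image of a cluster monomial of degree $m$ is zero unless $m\in\Z^{I_\bi}$, in which case it is $[m]$-pointed. Apply (F3) to the set of unfrozen vertices of $\sd_\bi$ and correct by a frozen factor. This shows that $m$ is the degree of a localized cluster monomial of $\sd_\bi$. Now use (F2).

(c) By (a) and (F2), $\tR^{u,w}\otimes\CC$ embeds in $\cU(\sd_\bi)_\CC=\CC[\tG^{u,w}]$. Its image consists of the restrictions of regular functions on $\tG$.
\end{proof}

\subsection{Boundary valuations}
Directly from Definition \ref{def:main},
\begin{equation}\label{eq:ineq}
\ord_D(z|_1)\ge\nu_D(z)\qquad\text{for all }z\in\LP(\sd_\bi).
\end{equation}

\begin{lemma}\label{lem:ord}
Equality holds in \eqref{eq:ineq} for every localized cluster monomial $z$.
\end{lemma}

\begin{proof}
The two sides agree on the initial variables. It suffices to show that $\ord_D$ satisfies the recursion of Lemma \ref{lem:val}(a).

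Commutators in $\tR$ induce a Poisson bracket on $\CC[\tG]$. By Proposition \ref{prop:restrict}(c), the closure of every double Bruhat cell is a Poisson subvariety. Consider the local ring of $\overline{\tG^{u,w}}$ at $D$, which is a discrete valuation ring. Its maximal ideal is a Poisson ideal. Writing functions as units times powers of a uniformizer, we obtain
\[
\ord_D\{f,g\}\ge\ord_Df+\ord_Dg .
\]
The classical limit of \eqref{eq:comm} is
\[
\{x,M_1+M_2\}-c_2x(M_1+M_2)=(c_1-c_2)xM_1 .
\]
Hence $\ord_DM_1\ge\ord_D(M_1+M_2)$, and likewise for $M_2$. This is the required recursion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:gen} and Proposition \ref{prop:restrict}(b), $R^{u,w}$ is generated by localized cluster monomials of central degree zero. Their classical limits are regular on the closure, so they satisfy $\nu_D\ge0$ by Lemma \ref{lem:ord}. Therefore
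\[
R^{u,w}\subseteq\bA_G(\bi)\subseteq\bU_G(\bi).
\]

Suppose that $z\in\bU_G(\bi)\setminus R^{u,w}$. The $L'_m$ are homogeneous. After subtracting an element of $R^{u,w}$, we may assume that $z=\sum_{m\notin C_\bi}c_mL'_m\ne0$. Dividing by a power of $q^{1/2}-1$ does not affect the $\nu_D$, so we may also assume that some $c_m|_1$ is nonzero.

The function $z|_1$ is regular on $\tG^{u,w}$ by (S1), and it has no pole along any $D\in\cD$ by \eqref{eq:ineq}. By normality it is regular on the closure. Proposition \ref{prop:restrict} then places it in the span of the $L'_m|_1$ with $m\in C_\bi$. This contradicts the linear independence of all the $L'_m|_1$.
\end{proof}

\section{Specialization to commutative rings}

\begin{theorem}\label{thm:rings}
For every commutative unital $\A$-algebra $\kk$, we have
\[
R^{u,w}\otimes_\A\kk=\bA_G(\bi)_\kk=\bU_G(\bi)_\kk .
\]
\end{theorem}

The difficulty is that poles might cancel after specialization. The following lemma is used to rule this out. For $D\in\cD$, put
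\[
\fp_D=\{f\in\tR^{u,w}\mid\nu_D(f)>0\}.
\]
By Proposition \ref{prop:restrict}(a) and (F2), the algebra $\tR^{u,w}_\kk=\tR^{u,w}\otimes\kk$ embeds in $\cU(\sd_\bi)_\kk$.

\begin{lemma}\label{lem:ideal}
Let $D=\overline{\tG^{u',w'}}\in\cD$.
\begin{enumerate}
\item[(a)] $\fp_D$ is the kernel of $\tR^{u,w}\to\tR^{u',w'}$.
\item[(b)] If $\kk$ is a field, the $\kk$-span $\fp_{D,\kk}$ of the image of $\fp_D$ equals $\{f\in\tR^{u,w}_\kk\mid\nu_D(f)>0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Theorem \ref{thm:main} for $\tG$, we have $\nu_D\ge0$ on $\tR^{u,w}$. Keeping only the terms with $\nu_D=0$ is therefore a graded homomorphism $\tR^{u,w}\to\LP(\sd_\bi)$ with kernel $\fp_D$. Its target is a domain, so by (J1) the ideal $\fp_D$ comes from some $J_{u'',w''}$. The minors in (J2) are cluster monomials. By Proposition \ref{prop:restrict}(b) and Lemma \ref{lem:ord}, such a minor maps into $\fp_D$ exactly when its classical limit vanishes on $D$. Thus $(u'',w'')=(u',w')$.

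(b) By (a), we obtain a graded embedding $\iota\colon\tR^{u',w'}\to\LP(\sd_\bi)$. We must show that $\iota\otimes\kk$ is injective. Let $x'_k$ be the variables of a seed $\sd_{\bi'}$ of $(u',w')$. Choose a translation-invariant total order on $\Z^{I_\bi}$ in which smaller values of $\nu_D$ give larger exponents. The minor $x'_k$ is a cluster variable of $\tR$. By Proposition \ref{prop:restrict}(b) and Lemma \ref{lem:val}(b), the leading coefficient of $\iota(x'_k)$ is a unit. Let $l_k$ be its leading exponent.

We claim that the $l_k$ are linearly independent. Otherwise $\sum m_kl_k=0$ for a primitive integer vector $m$. Leading exponents determine weights and $q$-commutation factors, so $x'^m$ is central of weight zero in $\LP(\sd_{\bi'})_\K$. The elements $x'^m-a$, $a\in\K^\times$, then generate infinitely many graded completely prime ideals of this quantum torus. The torus is a localization of $\tR^{u',w'}_\K$, so this contradicts (J1).

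Hence $\iota\otimes\kk$ is injective on polynomials in the $x'_k$. Any nonzero element of $\tR^{u',w'}_\kk$ becomes a nonzero polynomial after multiplication by a monomial. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rings}]
Theorem \ref{thm:main} gives $R^{u,w}\otimes\kk\subseteq\bA_G(\bi)_\kk\subseteq\bU_G(\bi)_\kk$. It remains to prove $\bU_{\tG}(\bi)_\kk\subseteq\tR^{u,w}_\kk$, since we can then pass to central degree zero.

First let $\kk$ be a field, and suppose that $z\in\bU_{\tG}(\bi)_\kk\setminus\tR^{u,w}_\kk$. The element $z$ is a $\kk$-linear combination of images of elements of $\cU(\sd_\bi)$. By Theorem \ref{thm:main}, some product $\fp_{D_1}\cdots\fp_{D_n}$ multiplies $z$ into $\tR^{u,w}_\kk$. Take $n$ minimal, and replace $z$ by a suitable element of $\fp_{D_2}\cdots\fp_{D_n}z$. We may then assume that $\fp_{D,\kk}\,z\subseteq\tR^{u,w}_\kk$ for a single $D$. Since $\nu_D(z)\ge0$, Lemma \ref{lem:ideal}(b) gives
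\[
\fp_{D,\kk}\,z\subseteq\fp_{D,\kk}.
\]
This persists when we subtract an element of $\tR^{u,w}_\kk$ from $z$. So we may assume that $z$ involves only the $L'_m$ with $m\notin C_\bi$.

Choose a translation-invariant total order in which the columns of $\tB$ are negative. Then $L'_m$ has leading exponent $m$, and the leading exponent $m_0$ of $z$ lies outside $C_\bi$. By \eqref{eq:chevalley}, the ideal $\fp_{D,\kk}$ contains a frozen factor $x^d$. All the elements $x^dz^t$, $t\ge0$, lie in $\tR^{u,w}_\kk$, so $d+tm_0\in C$ for all $t$. Divide the inequalities of (S3) by $t$ and let $t\to\infty$. We get $m_0\in C_\bi$, a contradiction.

For general $\kk$, consider the map of free $\A$-modules
\[
\psi\colon\bigoplus_{m\notin C_\bi}\A L'_m\longrightarrow\LP(\sd_\bi)\big/\{z\mid\nu_D(z)\ge0\text{ for all }D\in\cD\}.
\]
The assertion is that $\psi\otimes\kk$ is injective. Restrict $\psi$ to the span of finitely many basis elements. The resulting matrix is injective over every residue field of $\A$, so its maximal minors generate the unit ideal. It therefore has a left inverse, and it stays injective over every $\kk$.
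\end{proof}

\section{The factoriality criterion}\label{sec:criterion}

Call a nonzero nonunit $p$ of a domain $A$ \emph{prime} if $pA=Ap$ and $A/pA$ is a domain. The necessity part of Theorem \ref{C} rests on the following property of arbitrary quantum seeds.

\begin{lemma}\label{lem:normal}
Let $A=\bU(\td,S)_\K$. Every nonzero $\Delta\in A$ with $\Delta A=A\Delta$ is a product of a unit and prime elements.
\end{lemma}

\begin{proof}
The quantum torus $\cT=\LP(\td)_\K$ is a noetherian Ore localization of $A$. Hence $\Delta\cT$ is a two-sided ideal \cite[Theorem 10.18]{GW}. The conjugate of $\Delta$ by a monomial lies in this ideal and has the same Newton polytope as $\Delta$, so it is a scalar multiple of $\Delta$. It follows that $\Delta=x^mc$ with $c$ central.

The same holds in every seed. So $\Delta$ $q$-commutes with both sides of each exchange relation $x_kx_k'=M_1+M_2$ of $\td$. This forces $d_km_k=0$ for all unfrozen $k$, so $x^m$ is a frozen factor. By compatibility, the centre of $\cT$ is a Laurent polynomial ring spanned by frozen factors, and it is the same for all seeds.

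Factor $c$ into irreducible elements of the centre. Multiply each factor by a frozen factor so that its order in every frozen variable is zero. Then $\Delta$ is a product of a unit, of variables $x_j$ with $j\in I_\fr\setminus S$, and of the rescaled factors $p$. All of these are normal in $A$. The $x_j$ are prime, since $x_jA$ consists of the elements of positive order in $x_j$.

The lattice $\ker\Lambda$ is a direct summand of $\Z^I$. So $\cT/p\cT$ is a quantum torus over a commutative domain, hence a domain. It remains to show that $A\cap p\cT=pA$. Let $z\in A\cap p\cT$, and let $\cT'$ be the torus of the seed obtained by mutation at $k$. Then $zx_k^a\in p\cT'$ for large $a$. In $\cT'$, the element $x_k$ is a sum of two monomials whose ratio is not central, so $x_k\notin p\cT'$. Hence $z\in p\cT'$. Iterating, we find that $p^{-1}z$ lies in every quantum torus. Its orders in the frozen variables are those of $z$, so it lies in $A$.
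\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $L\subseteq\Z^{I_\bi}$ be the lattice of exponents of central degree zero, and let $L_\fr=L\cap\Z^{I_\fr}$. The frozen factor $\Delta_{u\lambda,\lambda}\Delta_{\mu,w^{-1}\mu}$ has central degree $\lambda+\mu$. By \eqref{eq:chevalley}, condition (4) therefore says that
\[
\dv\colon L_\fr\to\Z^\cD,\qquad m\mapsto(\nu_D(x^m))_D,
\]
is surjective. Over $\CC$ or $\K$, a unit of $\cU(\sd_\bi)$ is a monomial in every seed, so it is a scalar multiple of a frozen factor.

(3)$\Leftrightarrow$(4). The cell $G^{u,w}$ has trivial class group, and its units modulo scalars form $L_\fr$. So the class group of the normal affine variety $\overline{G^{u,w}}$ is the cokernel of $\dv$.

(4)$\Rightarrow$(1). We rescale the seed by frozen factors, as in \cite{Fr}. Let $f_k$ denote the standard basis vectors of $\Z^{I_\bi}$. Frozen factors realize every central degree, and $\dv$ is surjective. So $L$ has a basis consisting of:
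\begin{itemize}
\item for each $k\in I_\uf$, a vector in $f_k+\Z^{I_\fr}$ on which all $\nu_D$ vanish;
\item for each $D\in\cD$, a vector $p_D\in L_\fr$ with $\dv(p_D)=D$;
\item a basis $S$ of $\ker(\dv)$.
\end{itemize}
The columns of $\tB$ lie in $L$. Expressing them and $\Lambda$ in this basis gives a quantum seed $\td$ with $\LP(\td)=\LP(\sd_\bi)^\circ$, in which the last two families are frozen.

The seeds $\td$ and $\sd_\bi$ have the same principal part and the same monomials $x^{\tB e_k}$, and their unfrozen variables differ by frozen factors. These properties are preserved by mutation. Hence the localized cluster monomials of $\td$ are those of $\sd_\bi$ that have central degree zero, and $\cU(\td)_\kk=\cU(\sd_\bi)_\kk^\circ$. By construction, $\nu_D$ is the order in the frozen variable $x^{p_D}$. Now (F1) gives $\bU(\td,S)_\kk=\bU_G(\bi)_\kk$ and $\bA(\td,S)_\kk=\bA_G(\bi)_\kk$. Apply Theorem \ref{thm:rings}.

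(1)$\Rightarrow$(2) is immediate.

(2)$\Rightarrow$(4). Put $A=R^{u,w}\otimes\K=\bU_G(\bi)_\K$ and $\Delta=\Delta_{u\varrho,\varrho}\Delta_{\varrho,w^{-1}\varrho}$. The element $\Delta$ is a frozen factor of $\sd_\bi$, so it is normal in $A$. By \eqref{eq:chevalley}, $\nu_D(\Delta)>0$ for every $D\in\cD$. By Lemma \ref{lem:normal}, $\Delta$ is a product of a unit and prime elements of $A$. Each prime factor $p$ is invertible in $\cU(\sd_\bi)_\K$, so it is a scalar multiple of $x^m$ for some $m\in L_\fr$. Then
\[
pA=\{z\in\cU(\sd_\bi)^\circ_\K\mid\nu_D(z)\ge\nu_D(p)\text{ for all }D\}
\]
contains a product of ideals $\fp_D^\circ$. As $p$ is prime, $pA$ contains one of them, say $\fp_{D'}^\circ$.

By Lemma \ref{lem:ideal}(a) and Proposition \ref{prop:restrict}(c), the classical limits of the elements of $\fp_{D'}^\circ$ span the ideal of $D'$. One of these limits has order one along $D'$. For each $D\ne D'$, one of them has order zero along $D$. By \eqref{eq:ineq}, $\nu_{D'}(p)\le1$ and $\nu_D(p)=0$ for $D\ne D'$. Since $p$ is not a unit, $\dv(m)=D'$. Every element of $\cD$ occurs in the divisor of $\Delta$, so every element arises in this way from some factor $p$. Thus $\dv$ is surjective.
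\end{proof}

\end{document}
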